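\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\w}{\mathfrak w}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bG}{\mathbf G}
\newcommand{\bD}{\mathbf D}
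\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pol}{Pol}

\begin{document}

\title[Measure rigidity for split abelian actions]
{Rigidity of invariant measures for split abelian actions
without ergodicity or maximality assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the ergodic measures of an arbitrary connected $\R$-split abelian
group acting on a compact arithmetic quotient of a semisimple group. Each
such measure either has an algebraic rank one factor of positive entropy or
is an extension of a zero entropy measure by Haar measures. A corresponding
structure theorem holds on all arithmetic quotients under a condition on the
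centralizer of the acting group. The main step shows that the Zariski
closures of the supports of the stable and unstable conditional measures
come from one subgroup defined over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the action of a connected $\R$-diagonalizable
group $A\cong\R^k$ on an arithmetic quotient $G/\Gamma$. Conjectures of
Furstenberg, Katok and Spatzier, and Margulis predict that for $k\ge2$ its
ergodic measures are algebraic unless a rank one factor intervenes
\cite{KS,M}. Beginning with Rudolph's theorem \cite{Ru}, progress has
concerned the part of a measure which carries entropy. Building on
\cite{KS}, Kalinin and Spatzier showed that an ergodic measure is an
extension of a zero entropy measure by Haar measures, provided that certain
singular elements of $A$ have ergodic components saturated by coarse
Lyapunov leaves \cite[Theorem 3.1]{KaS}. This is a hypothesis on the unknown
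measure, and it can seldom be checked.

The hypothesis has since been removed for several classes of actions. For
automorphisms of tori and nilmanifolds see \cite{EL22,W}, and for joinings
see \cite{EL19}. On quotients of semisimple groups, the high and low entropy
methods \cite{EK,L,EKL,EL08} led Einsiedler and Lindenstrauss to a structure
theorem for the case when $A$ is a \emph{maximal} split torus of a normal
subgroup \cite{EL15}. In \cite{EL23} they dispensed with maximality for
irreducible quotients of forms of $\SL_2\times\dots\times\SL_2$. These two
papers are the closest to ours. We know of no earlier classification for
general non-maximal $A$ in other semisimple groups.

Here we remove both the ergodicity hypothesis and maximality. Our theorem
applies to \emph{every} $A$ if $G$ is semisimple and $\Gamma$ is a uniform
arithmetic lattice. It applies to \emph{every} arithmetic quotient, compact
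or not and semisimple or not, if the centralizer of $A$ has no nontrivial
unipotent elements. It says that all the entropy of an ergodic measure is
accounted for by Haar measure on the orbits of a subgroup $H$ and by finitely
many rational subquotients on which $A$ acts with rank one. For example, let
$\Gamma\subset\SL(p,\R)$ come from a division algebra of odd prime degree
$p$. Then Haar measure is the only ergodic measure of positive entropy for
any connected diagonal group of dimension at least two.

Section 2 fixes notation, and the results are stated in Section 3. In
Section 4 we deduce the main theorem from a rationality theorem, which is of
interest already for flows and is proved in Sections 5 and 6. The corollaries
are proved in Section 7.

The idea is the following. Let $P^+$ be the Zariski closure of the support of
the unstable conditional measures. Each point determines a translate of $P^+$
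in a flag variety. This subvariety depends on the past of the point and
contains its future. Past and future share only a sublinear amount of
information, while distinct subvarieties have exponentially small overlaps.
So these subvarieties form a set of dimension zero. It follows that $P^+$ and
its stable analogue $P^-$ are the horospherical subgroups of one group $M$,
and that many elements of $\Gamma$ lie superexponentially close to a
conjugate of $M$. A transcendence criterion turns these approximations into
an exact rational subgroup. Applying this to a self-joining of the measure
produces invariance. Neither the high nor the low entropy method is used.

Two ideas are taken from \cite{EL23}, which in turn draws on \cite{Bo,BL}.
One is to play very close returns along unipotent leaves against the
integrality of $\Gamma$. The other is to obtain invariance by conditioning on
a factor which determines a leafwise measure; see also \cite{EL22}.
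Generating rational subgroups by close returns is familiar from \cite{EMV}.
The near independence of past and future underlies \cite{BPS}, and joint
integrability of supports is a theme of \cite{BEFR}. The new ingredients are
the dimension estimate of Proposition \ref{zero}, which controls the
centralizer direction, and the passage to an exact subgroup in Section 6.

\section{Preliminaries and Notations.}

\subsection{Arithmetic $\R^k$ Actions.}\label{setting}
Let $\bG\subset\SL_m$ be a connected algebraic group defined over $\Q$, let
$G$ be the identity component of $\bG(\R)$, and let $\g$ be its Lie algebra.
Let $\Gamma$ be a lattice in $G$ of finite index in $G\cap\SL(m,\Z)$, and put
$X=G/\Gamma$. Let $\fa\subset\g$ be an abelian subalgebra consisting of
$\R$-diagonalizable matrices. The group $A=\exp\fa\cong\R^k$, $k\ge1$, acts
on $X$ by left translations. Throughout, $\mu$ is an ergodic $A$-invariant
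probability measure on $X$.

The nonzero weights of $\fa$ on $\g$ are the \emph{Lyapunov exponents}, and
their kernels are the \emph{Lyapunov hyperplanes}. A \emph{coarse exponent}
$\chi$ is a class of positively proportional exponents. We write $\g^\chi$
for the sum of the corresponding weight spaces, $U_\chi=\exp\g^\chi$, and
$\g^0$ for the centralizer of $\fa$. An $A$-invariant subspace $V\subset\g$
is the direct sum of $V^0=V\cap\g^0$ and the spaces $V^\chi=V\cap\g^\chi$.
For $b\in A$, the unstable and stable horospherical subgroups are denoted by
$U_b^+$ and $U_b^-$.

Let $\g_u$ be the ideal of $\g$ generated by the nilpotent matrices in
$\g(\Q)$. Our only hypothesis on the action is
\begin{equation}\tag{Z}
\g_u^0\ \text{ contains no nonzero nilpotent matrix.}
\end{equation}
If $\Gamma$ is uniform, every unipotent element of $\bG(\Q)$ lies in the
unipotent radical \cite{BHC}. So (Z) holds in each of the following cases.
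\begin{itemize}
\item $\bG$ is semisimple, $\Gamma$ is uniform, and $A$ is arbitrary.
\item $\Gamma$ is uniform, and $A$ fixes no nonzero vector in the Lie algebra
of the unipotent radical.
\item The centralizer of $A$ has no nontrivial unipotent element. For
$G=\SL(m,\R)$ this means that some element of $A$ has distinct eigenvalues.
\end{itemize}

\subsection{Leafwise Measures.}
Let $U\subset G$ be a closed connected subgroup which is normalized by $A$
and contracted by some element of $A$. It acts freely at almost every point.
The leafwise measures $\mu_x^U$ are Radon measures on $U$, defined up to a
scalar, which describe the conditional measures of $\mu$ on pieces of
$U$-orbits. We write $\mu_x^\chi$ when $U=U_\chi$. The following facts are
standard; see \cite[\S\S6--8]{EL10}, \cite{EK}, \cite[\S9]{MT} and the
summary in \cite[\S2]{EL18}. The first four do not require ergodicity.

\begin{enumerate}
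\item[(L1)] On a conull set we have $e\in\supp\mu_x^U$, and
$\mu_{ux}^U\,u\propto\mu_x^U$ whenever $x$ and $ux$ lie in this set. Any
conull set contains $ux$ for a.e.\ $x$ and $\mu_x^U$-a.e.\ $u$. For $b\in A$
we have $\mu_{bx}^U\propto b\mu_x^Ub^{-1}$ a.e.
\item[(L2)] If almost all $\mu_x^U$ are invariant under left translations by
a subgroup $J\subset U$, then $\mu$ is $J$-invariant.
\item[(L3)] The leafwise measure on $U_b^+$ is proportional to the image,
under multiplication, of the product of the $\mu_x^\chi$ with
$U_\chi\subset U_b^+$.
\item[(L4)] If a $\sigma$-algebra consists (mod 0) of $U$-invariant sets,
then the conditional measures of $\mu$ with respect to it have the same
leafwise measures on $U$ as $\mu$. By Hopf's argument, this applies to any
$\sigma$-algebra of sets invariant under an element of $A$ which contracts
$U$.
\item[(L5)] Let $b\in A$, and let $\mu'$ be an ergodic $b$-invariant
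probability measure. There is a measurable partition $\xi$ such that a.e.\
$\xi(x)=V_xx$ with $V_x$ a bounded neighborhood of $e$ in $U_b^+$, the
partition $b^{-1}\xi$ refines $\xi$, and
$H_{\mu'}(b^{-1}\xi\mid\xi)=h_{\mu'}(b)<\infty$. This entropy vanishes
exactly when the leafwise measures on $U_b^+$ are point masses.
\end{enumerate}

\subsection{Support Groups and Rational Hulls.}
The next two lemmas are well known, cf.\ \cite{KaS,EK,EL08}.

\begin{lemma}\label{const}
Let $A$ act on a finite-dimensional real vector space diagonalizably and with
positive eigenvalues. Then a measurable equivariant family of subspaces $E_x$
is a.e.\ equal to one $A$-invariant subspace.
\end{lemma}

\begin{proof}
For $b\in A$ every $b$-orbit in the Grassmannian converges, so recurrent
points are fixed. Thus $E_{bx}=bE_x=E_x$ a.e., and we use ergodicity.
\end{proof}

\begin{lemma}\label{support}
There is a connected algebraic subgroup $P_U\subset U$, normalized by $A$,
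which for a.e.\ $x$ is the Zariski closure of $\supp\mu_x^U$, and also of the
intersection of $\supp\mu_x^U$ with any neighborhood of $e$. On a conull set,
two points $x$ and $ux$ with $u\in U$ always have $u\in P_U$. If
$U'\subset U$, then $P_{U'}\subset P_U$.
\end{lemma}

\begin{proof}
By Lemma \ref{const}, the space of polynomials on $U$ of degree at most $d$
which vanish on $\supp\mu_x^U$ near $e$ is $A$-invariant and a.e.\
independent of $x$. Let $P_U$ be the common zero set of these spaces. It is
defined by finitely many equations, so it contains the part of
$\supp\mu_x^U$ in some neighborhood of $e$. By recurrence under an element
contracting $U$, it contains the whole support. This proves the claims on
Zariski closures.

By (L1), $P_Uu=P_U$ whenever $x$ and $ux$ are typical. Hence the algebraic
group $\{u:P_Uu=P_U\}\subset P_U$ contains $\supp\mu_x^U$, and so equals
$P_U$. It is connected because $U$ is unipotent. The last claim follows from
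the preceding one and (L1) for $U'$.
\end{proof}

We call $P_U$ the \emph{support group}. We write $P_\chi$ and $P_b^\pm$ when
$U=U_\chi$ and $U=U_b^\pm$. Let $\p_\chi$ be the Lie algebra of $P_\chi$. By
(L3), the Lie algebra of $P_b^\pm$ is the sum of those $\p_\chi$ for which
$U_\chi\subset U_b^\pm$. We denote by $\p$ the subalgebra generated by all
the $\p_\chi$.

A subspace $V\subset\g$ is \emph{rational at} $x=g\Gamma$ if it is spanned by
vectors of the lattice $\Lambda_x=\Ad(g)\g(\Z)$, where $\g(\Z)$ is the set of
integer matrices in $\g$. It is \emph{$\mu$-rational} if this holds for a.e.\
$x$. Let $V$ be any $A$-invariant subspace. By Lemma \ref{const}, the
smallest subspace which contains $V$ and is rational at $x$ is $A$-invariant
and a.e.\ independent of $x$. We call it the \emph{hull} $\overline V$ of $V$.

If $V$ is an ideal of a $\mu$-rational subalgebra $\fl$, then so is
$\overline V$. Indeed, for $Y\in\fl\cap\Lambda_x$ the space
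$\{Y'\in\overline V:[Y,Y']\in\overline V\}$ contains $V$ and is rational at
$x$.

\section{Main Results.}

\subsection{Rigidity of Invariant Measures}

\begin{theorem}\label{main}
Let $X=G/\Gamma$ and $A$ be as in Section \ref{setting} and satisfy
\textup{(Z)}. Let $\mu$ be any ergodic $A$-invariant probability measure on
$X$. Then there are a closed subgroup $N\supset A$ and closed connected
normal subgroups $H\subset S$ and $S_1,\dots,S_r$ of $N$, with $r\ge0$ and
$H\subset S_i\subset S$, which have the following properties.
\begin{enumerate}
\item $\mu$ is carried by a closed orbit $Nx_0$. In $Nx_0$ all orbits of
$H$, $S_i$ and $S$ are closed and have finite volume.
\item $\mu$ is $H$-invariant.
\item The Lie algebras satisfy
$\s/\h=\s_1/\h\oplus\dots\oplus\s_r/\h$. The group $A$ acts on each summand
with rank one: the kernel of its action on $\s_i/\h$ is $\exp\w_i$, where
$\w_1,\dots,\w_r$ are distinct Lyapunov hyperplanes.
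\item For every $b\in A$, the support of almost every leafwise measure on
$U_b^-$ is a Zariski dense subset of $S\cap U_b^-$.
\item The space of $S$-orbits in $Nx_0$ is a quotient of $N/S$ by a discrete
subgroup. Every element of $A$ has zero entropy for the image of $\mu$ in
this algebraic factor.
\end{enumerate}
\end{theorem}

The proof occupies Sections 4--6.
\smallskip

\noindent{\bf Remark 1}. If $r=0$, then $S=H$. In this case $\mu$ is an
extension of an algebraic factor of zero entropy by Haar measures, and its
stable conditional measures are Haar measures on the groups $H\cap U_b^-$.
This is the conclusion of \cite[Theorem 3.1]{KaS}. The closed orbit of a
normalizer, which is an additional assumption in part (5) of that theorem,
comes for free.
\smallskip

\noindent{\bf Remark 2}. Products of geodesic flows show that the groups
$S_i$ cannot be omitted. We make no claim about the zero entropy factor.
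\smallskip

\noindent{\bf Remark 3}. Theorem \ref{main} does not contain the earlier
results in their full generality. The paper \cite{KaS} allows non-arithmetic
lattices and, for weakly mixing measures, complex eigenvalues. The papers
\cite{EL15,EL23} allow $p$-adic factors and some noncompact cases in which
(Z) fails. On the other hand, by Margulis' arithmeticity theorem our setting
includes, up to finite covers and compact extensions, all irreducible uniform
lattices in higher rank semisimple groups with finite center and no compact
factors. We do not know whether (Z) is needed.

\begin{corollary}[Semisimple Case]\label{semisimple}
Let $\bG$ be semisimple, $\Gamma$ uniform, and $A$ arbitrary. Then at least
one of the following holds.
\begin{enumerate}
\item $S=H$, so that $\mu$ is as in Remark 1.
\item The action on $Nx_0$ has an algebraic factor on which $A$ acts through
a one-parameter group, and the image of $\mu$ there has positive entropy.
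\end{enumerate}
\end{corollary}

\begin{corollary}[Irreducible Case]\label{irreducible}
Let $\bG$ be $\Q$-almost simple and $\dim A\ge2$. Assume that $\Gamma$ is
uniform or, more generally, that \textup{(Z)} holds. If $h_\mu(b)>0$ for some
$b\in A$, then either $\mu$ is the Haar measure on $X$, or $\mu$ is carried
by a closed orbit of a subgroup of dimension less than $\dim G$.
\end{corollary}

\begin{corollary}[Division Algebras]\label{division}
Let $D$ be a central division algebra over $\Q$ of prime degree $p\ge3$, and
let $\Gamma\subset\SL(p,\R)$ be the group of elements of reduced norm one in
an order of $D$. Let $A$ be any connected group of diagonal matrices with
$\dim A\ge2$. If $h_\mu(b)>0$ for some $b\in A$, then $\mu$ is the Haar
measure on $\SL(p,\R)/\Gamma$.
\end{corollary}

These corollaries are proved in Section 7.

\subsection{Rationality of the Support Groups}
Theorem \ref{main} rests on the following result, in which $A$ may be a flow.

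\begin{theorem}\label{rational}
Assume \textup{(Z)}, and let $\s$ be the hull of $\p$. Then $\s$ is a Lie
subalgebra, and $\s^\chi=\p_\chi$ for every coarse exponent $\chi$. The
radical $\fr$ of $\s$ consists of nilpotent matrices, and $\fr^0=0$.
\end{theorem}

Thus neither Lie brackets nor the passage to the rational hull can create a
stable or unstable direction in which the measure does not already spread.

\section{Proof of Theorem \ref{main}}

\subsection{Scheme of the Proof}
In this section we assume Theorem \ref{rational}. For each Lyapunov
hyperplane $\w$ we consider the smallest $\mu$-rational ideal of $\s$ modulo
which $\w$ acts trivially. Using a self-joining, we show that $\mu$ is
invariant along those coarse Lyapunov directions of this ideal whose kernel
is $\w$. The intersection of these ideals is $\h$. We then construct the
closed orbit and compute the entropy of the factor.

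\subsection{Invariance associated with one hyperplane.}

\begin{lemma}\label{stabilizer}
The group $J_x=\{u\in U_\chi:\mu_x^\chi u\propto\mu_x^\chi\}$ is a.e.\ equal
to one connected group $J_\chi$, and $\mu$ is $J_\chi$-invariant.
\end{lemma}

\begin{proof}
The argument is standard, cf.\ \cite{EK}. The groups $J_x$ are closed and
equivariant. By Lemma \ref{const}, their identity components are a.e.\ equal
to one group $J_\chi$. If $J_x\ne J_\chi$, then the distance from $e$ to
$J_x\setminus J_\chi$ is positive, and it tends to zero along the orbit of an
element contracting $U_\chi$. This contradicts recurrence. Similarly, the
derivative at $e$ of the proportionality factor is an equivariant linear form
on the Lie algebra of $J_\chi$, so it vanishes by recurrence. Thus
$\mu_x^\chi$ is right $J_\chi$-invariant, and $J_\chi\subset P_\chi$.

By (L1), $J_{ux}=uJ_xu^{-1}$ for typical $x$ and $ux$. So a Zariski dense
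subset of $P_\chi$ normalizes $J_\chi$, and $J_\chi$ is normal in $P_\chi$. A
Radon measure which is right invariant under a closed normal unimodular
subgroup is also left invariant under it. Now apply (L2).
\end{proof}

Let $\fj_\chi$ be the Lie algebra of $J_\chi$. For a Lyapunov hyperplane
$\w$, let $\n_\w$ be the subalgebra generated by the $\p_\psi$ with
$\ker\psi\ne\w$, and let $\fk_\w$ be its hull. By Theorem \ref{rational}, the
sum of these $\p_\psi$ is $[\w,\s]$. This space is complementary to the
centralizer of $\w$ in $\s$ and is normalized by it. Hence $\n_\w$ and
$\fk_\w$ are ideals of $\s$, and $\w$ acts trivially on $\s/\fk_\w$.

\begin{proposition}\label{wall}
If $\ker\chi=\w$, then $\fk_\w^\chi\subset\fj_\chi$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the $\sigma$-algebra of $\exp\w$-invariant sets. The
relatively independent joining
$\int\mu_x^{\mathcal E}\times\mu_x^{\mathcal E}\,d\mu(x)$ is invariant under
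the diagonal action of $A$ on $X\times X$. It has two properties.
\begin{enumerate}
\item[(i)] $\mu_x^\chi\propto\mu_{x'}^\chi$ for almost every $(x,x')$.
\item[(ii)] If $\ker\psi\ne\w$, then its leafwise measure on
$U_\psi\times\{e\}$ at $(x,x')$ is $\mu_x^\psi$.
\end{enumerate}
Property (i) holds because $\exp\w$ centralizes $U_\chi$, so that the
proportionality class of $\mu_x^\chi$ is $\mathcal E$-measurable. For (ii) we
use (L4) twice. The conditional measures over the second coordinate are
$\mu_{x'}^{\mathcal E}\times\delta_{x'}$, and some element of $\exp\w$
contracts $U_\psi$.

By (L4) again, a typical $A$-ergodic component $\tilde\mu$ of the joining
still has these properties, and its marginals are $\mu$. Condition (Z) passes
to $\bG\times\bG$, so Theorem \ref{rational} applies to $\tilde\mu$. We mark
the corresponding objects with a tilde.

By (ii) and Lemma \ref{support}, $\tilde\s$ contains $\n_\w\oplus0$. The
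space $\{Y:(Y,0)\in\tilde\s\}$ is $\mu$-rational, so it contains $\fk_\w$.
Therefore
$$\fk_\w^\chi\oplus0\subset\tilde\s^\chi=\tilde\p_\chi .$$
On the other hand, if $(x,x')$ and $(ux,u'x')$ are typical and
$u,u'\in U_\chi$, then (i) and (L1) give
$\mu_x^\chi u^{-1}\propto\mu_x^\chi u'^{-1}$. So the leafwise measures of
$\tilde\mu$ are carried by the Zariski closed set
$\{(u,u'):u^{-1}u'\in J_\chi\}$. This set then contains $\tilde P_\chi$, and
the proposition follows.
\end{proof}

\subsection{Construction of the subgroups.}
Define $\mu$-rational ideals of $\s$ by
$$\h=\bigcap_\w\fk_\w,\qquad \s_\w=\bigcap_{\w'\ne\w}\fk_{\w'},$$
where an empty intersection means $\s$. If $\ker\chi=\w$, then
$\p_\chi\subset\s_\w$. So $\h+\sum_\w\s_\w$ contains $\p$, and hence equals
$\s$. We have $\s_{\w'}\subset\fk_\w$ for $\w'\ne\w$, and
$\s_\w\cap\fk_\w=\h$. Thus $\s/\h$ is the direct sum of the ideals
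$\s_\w/\h\cong\s/\fk_\w$.

Let $\s_1,\dots,\s_r$ be those $\s_\w$ which differ from $\h$. For each of
them $A$ acts nontrivially on $\s/\fk_\w$, since otherwise $\fk_\w$ would
contain $\p$ and hence $\s$. Let $H,S_i,S$ be the connected subgroups with
Lie algebras $\h,\s_i,\s$. We have proved conclusion (3). Conclusion (4)
follows from $\s^\chi=\p_\chi$.

Let $V$ be one of $\h,\s_i,\s$. The covolume $c(x)$ of $\Lambda_x\cap V$ in
$V$ satisfies $c(bx)=\det(\Ad(b)|_V)\,c(x)$. By recurrence the determinant is
one, and by ergodicity $c$ is constant. So there is an $A$-fixed vector $z_V$
spanning $\bigwedge^{\dim V}V$ such that $g^{-1}z_V$ is integral for a.e.\
$g\Gamma$. Let $z$ be the tuple of these vectors, and let $N$ be its
stabilizer in $G$. The orbit $\Gamma g^{-1}z$ is an $A$-invariant function of
$g\Gamma$ with countably many values. Hence it is a.e.\ equal to one orbit
$\Gamma g_0^{-1}z$. The set where this equality holds is $Nx_0$, where
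$x_0=g_0\Gamma$. It is closed because $\Gamma g_0^{-1}z$ is discrete.

Each $V$ is normalized by $N$ and is rational at all points of $Nx_0$. Its
radical $V\cap\fr$ consists of nilpotent matrices. So $V$ is the Lie algebra
of a connected algebraic group without nontrivial characters. In particular
$S\subset N$. By the theorem of Borel and Harish-Chandra \cite{BHC}, the
orbits of $H,S_i,S$ in $Nx_0$ are closed and have finite volume. This proves
conclusion (1).

\subsection{Invariance under $H$.}
Let $\n$ be the subalgebra generated by the spaces $\h^\chi$. It is an ideal
of $\h$, and it contains $\h\cap\fr$ because $\fr^0=0$. By Proposition
\ref{wall} and Lemma \ref{stabilizer}, $\mu$ is invariant under the group
$H'$ generated by the unipotent groups $\exp\h^\chi$.

We claim that $\overline\n=\h$. Let $\fc/\fr$ be the ideal complementary to
$(\h+\fr)/\fr$ in the semisimple algebra $\s/\fr$. Then $\fc+\overline\n$ is
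a $\mu$-rational subalgebra containing every $\s^\chi=\fc^\chi+\h^\chi$, so
it equals $\s$. Since $\fc\cap\h\subset\h\cap\fr\subset\n$, the claim
follows.

A typical $H'$-ergodic component of $\mu$ is carried by a closed $H$-orbit.
By Ratner's theorem \cite{Ra}, it is the invariant probability measure on an
orbit $H''x$, where $H''$ is closed and connected and
$H'\subset H''\subset H$. We may take $x$ typical. By the Borel density
theorem \cite{Da}, the Zariski closure of the stabilizer of $x$ in $H''$
contains all unipotent one-parameter subgroups of $H''$. Its Lie algebra is
rational at $x$ and contains $\n$, so it is $\h$. Hence $H''$ is Zariski
dense in $H$, and its Lie algebra is an ideal of $\h$. This ideal contains
the radical, so it is algebraic, and therefore $H''=H$. This proves
conclusion (2).

\subsection{Entropy of the factor.}
Let $\Gamma_0$ be the stabilizer of $x_0$ in $N$. Since $Sx_0$ is closed, the
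countable group $\Gamma_0S/S$ is closed in $N/S$, and hence discrete. Let
$\mathcal B$ be the $\sigma$-algebra lifted from the quotient.

Fix $b\in A$, a typical $b$-ergodic component $\mu'$ of $\mu$, and a
partition $\xi$ as in (L5). By Lemma \ref{support} and the inclusion
$P_b^+\subset S$, the sets in $\mathcal B$ are unions of atoms of $\xi$
modulo $\mu'$. For a finite partition $\alpha$ coarser than $b^{-1}\xi$ this
gives
$$h_{\mu'}(b\mid\mathcal B)\ge
H_{\mu'}\Big(\alpha\Bigm|\mathcal B\vee\bigvee_{j\ge1}b^j\alpha\Big)\ge
H_{\mu'}(\alpha\mid\xi).$$
The supremum of the right side over $\alpha$ is $h_{\mu'}(b)<\infty$. By the
Abramov--Rokhlin formula, the factor has zero entropy for $\mu'$. Integrating
over the components gives conclusion (5).

It remains to prove Theorem \ref{rational}.

\section{The support groups are jointly integrable}

Condition (Z) is not used in this section. Fix $a\in A$ such that no Lyapunov
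exponent vanishes on $\log a$ and all nonzero powers of $a$ are ergodic. By
the spectral theorem and Fubini's theorem, almost every $a$ will do. Write
$U^\pm=U_a^\pm$ and $P^\pm=P_a^\pm$, with Lie algebras $\fu^\pm$ and
$\p^\pm$, and put $h=h_\mu(a)$. Let $\lambda>0$ be a lower bound for the
absolute values of the Lyapunov exponents on $\log a$. We state the
constructions for $a$ and $U^+$, and use them also for $a^{-1}$ and $U^-$.

Put $B_\rho=\{g\in G:\|g-e\|<\rho\}$. Let $\Pol_d$ be the space of functions
on $P^+$ given by polynomials of degree at most $d$ in the matrix entries,
with the norm $\|f\|=\sup_{B_1\cap P^+}|f|$.

\subsection{\it Step 1: A set on which the estimates are uniform}
Take $\xi$ from (L5). Put $\xi_j=a^{-j}\xi$, and let $\mu_x^{(j)}$ be the
conditional measures for $\xi_j$. Let $\nu_x$ be the probability measure on
$V_x\cap P^+$ whose image under $u\mapsto ux$ is $\mu_x^{(0)}$. By
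recurrence, $\xi_j(x)$ shrinks to $x$ within its leaf as $j\to\infty$, for
a.e.\ $x$.

Choose a bounded open set $\Omega\subset G$ and $\rho>0$ such that
$B_\rho\Omega$ injects into $X$ and the image $X_0$ of $\Omega$ has positive
measure. For $x\in X_0$ let $g_x\in\Omega$ be its lift. Replacing $\xi$ by
some $\xi_j$, we may assume that $V_x\subset B_\rho$ on a subset of $X_0$ of
measure greater than $0.99\mu(X_0)$. We need three facts.
\smallskip

\emph{Decay of the conditional measures.} For every $R$ and a.e.\ $x$,
\begin{equation}\label{decay}
\limsup_{n\to\infty}\tfrac1n\log\nu_x(a^{-n}B_Ra^n)\le-h .
\end{equation}
Indeed, $\frac1n\log\mu_x^{(0)}(\xi_n(x))\to-h$ by (L5) and the ergodic
theorem. On a set of positive measure, $V_y$ contains a fixed neighborhood of
$e$. Given $\epsilon>0$, for large $n$ the orbit of $x$ visits this set at a
time $n'\in[(1-2\epsilon)n,(1-\epsilon)n]$. Then
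$a^{-n}(B_R\cap U^+)a^nx\subset\xi_{n'}(x)$, which gives \eqref{decay}.
\smallskip

\emph{A coding.} We follow an idea of Ma\~n\'e \cite{Ma}. For $x\in X_0$ let
$\tau(x)$ be the first return time to $X_0$. Define $\gamma(x)\in\Gamma$ by
$a^{\tau(x)}g_x=g_{a^{\tau(x)}x}\gamma(x)$. Let $\mathcal P$ be the partition
of $X$ into $X\setminus X_0$ and the level sets of $(\tau,\gamma)$. On the
set $\{\tau=j\}$ the integer matrix $\gamma(x)$ takes at most $e^{Cj}$
values, and $\tau$ is integrable by Kac's lemma. So $\mathcal P$ has finite
entropy. Put $\mathcal P_n=\bigvee_{j=0}^{n-1}a^{-j}\mathcal P$. The
Shannon--McMillan--Breiman theorem gives
\begin{equation}\label{smb}
\lim_{n\to\infty}\tfrac1n\log\mu(\mathcal P_n(x))\ge-h\quad\text{a.e.}
\end{equation}
Let $y,y'\in X_0$ lie in one atom of $\mathcal P_n$. Their first visit to
$X_0$ at a time $n'\ge n$ occurs simultaneously, and with the same product of
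the elements $\gamma$. So both $g_{y'}g_y^{-1}$ and its conjugate by $a^{n'}$
lie in $\Omega\Omega^{-1}$. Since $a$ is diagonalizable, there is a constant
$R_0$ such that
\begin{equation}\label{bowen}
a^ng_{y'}g_y^{-1}a^{-n}\in B_{R_0}.
\end{equation}

\emph{Spreading at one scale.} Fix $d$. For a.e.\ $z$ the support of $\nu_z$
is Zariski dense in $P^+$. By compactness of the unit sphere of $\Pol_d$,
there is $\eta>0$ such that $\nu_z\{|f|>2\eta\}>2\eta$ whenever $\|f\|=1$.
These $f$ are equicontinuous on bounded sets, and the atoms of $\xi_s$
shrink. So there are $\eta\in(0,1)$, an integer $s\ge1$ and a set $Y_d$ of
positive measure, all depending on $d$, with the following property.
\begin{itemize}
\item[($*$)] Let $z\in Y_d$ and $0\ne f\in\Pol_d$. The atoms of $\xi_s$ which
are disjoint from $\{uz:u\in P^+,\ |f(u)|\le\eta\|f\|\}$ have total
$\mu_z^{(0)}$-measure at least $\eta$.
\end{itemize}

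By Egorov's theorem we choose a set $K_1\subset X_0$ of typical points, with
$\mu(K_1)>0.9\mu(X_0)$, on which the following hold. We have
$V_x\subset B_\rho$. The relations \eqref{decay}, for $R=R_0$, and
\eqref{smb} hold uniformly. For each $d$, the frequency of visits to $Y_d$
under $a^s$ converges uniformly. Note that if $x$ and $y=ux$ lie in $K_1$ and
$u\in V_x$, then $u\in P^+$ and $g_y=ug_x$.

Put $c_0=0.1\mu(X_0)$ and $K^+=\{x\in K_1:\mu_x^{(0)}(K_1)\ge c_0\}$. Then
$\mu(K^+)\ge\mu(K_1)-c_0>0.8\mu(X_0)$. We define $K^-$ in the same way for
$a^{-1}$, with the same $\Omega$. The set $K=K^+\cap K^-$ has positive
measure.

\subsection{\it Step 2: Non-concentration near subvarieties}

\begin{lemma}\label{noncon}
For every $d$ there are $\delta,t_0>0$ such that, for all $x\in K_1$, all
$f\in\Pol_d$ with $\|f\|=1$, and all $0<t\le t_0$,
$$\nu_x\{u:\ ux\in K_1,\ |f(u)|\le t\}\le t^\delta .$$
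\end{lemma}

\begin{proof}
We work in the probability space $(\xi(x),\mu_x^{(0)})$. Put
$$T=\{ux:u\in V_x\cap P^+,\ |f(u)|\le t\},\qquad
T_j=\{y:\mu_y^{(j)}(T)>0\}.$$
Modulo null sets, the sets $T_j$ decrease and contain $T$. Call an atom of
$\xi_j$ \emph{good} if its conditional measure charges $a^{-j}Y_d$.

In a good atom choose a typical point $u_0x$, with $u_0\in V_x\cap P^+$, such
that $z=a^ju_0x\in Y_d$. The map $a^j$ takes the atom to $\xi(z)$, and the
point $uz$ corresponds to $a^{-j}ua^ju_0x$. The polynomial
$f'(u)=f(a^{-j}ua^ju_0)$ satisfies $\|f'\|\ge e^{-D(j+1)}$, where $D$ does
not depend on $x,f,j,u_0$. Suppose that $t\le\eta e^{-D(j+1)}$. Then ($*$),
applied to $f'$, shows that $T_{j+s}$ has conditional measure at most
$1-\eta$ in the atom.

Let $\kappa_i(y)$ be the number of good atoms among
$\xi_0(y),\xi_s(y),\dots,\xi_{(i-1)s}(y)$. Conditioning on $\xi_{is}$, we see
that
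$$\int_{T_{is}}(1-\eta)^{-\kappa_i}\,d\mu_x^{(0)}$$
does not increase when $i$ is replaced by $i+1$, as long as
$t\le\eta e^{-D(is+1)}$. In this range the integral is therefore at most one.
For all large $i$ we have $\kappa_i\ge i\mu(Y_d)/2$ a.e.\ on $K_1$. Hence
$\mu_x^{(0)}(T\cap K_1)\le(1-\eta)^{i\mu(Y_d)/2}$. The largest admissible $i$
is comparable to $\log(1/t)$, which proves the lemma.
\end{proof}

\subsection{\it Step 3: The supports form a set of dimension zero}
We encode $P^+$ by a linear subspace. Let $q=\dim(\g^0\oplus\fu^-)$, and let
$v_0\in\bigwedge^q\g$ span $\bigwedge^q(\g^0\oplus\fu^-)$. It is an
eigenvector of $A$. Its eigenvalue for $a$ is simple, and it is smaller than
all the others by a factor of at least $e^\lambda$. So $U^+v_0$ lies in an
affine hyperplane not containing $0$.

The map $u\mapsto uv_0$ is injective on $U^+$, and also on its complex
points. Indeed, if $uv_0=v_0$, then $\Ad(u)\log a-\log a$ lies in both
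$\fu^+$ and $\g^0\oplus\fu^-$. So $u$ commutes with $a$, and $u=e$.

Orbits of unipotent groups are Zariski closed. Hence $P^+v_0$ is cut out of
the hyperplane by homogeneous polynomials of some common degree $l\ge1$. Put
$$W^+=\Big(\bigwedge\nolimits^q\g\Big)^{\otimes l},\qquad
v=v_0^{\otimes l},\qquad E^+=\operatorname{span}(P^+v).$$
The representation $W^+$ is defined over $\Q$, and $E^+$ is invariant under
$A$ and $P^+$. The homogeneous polynomials become linear forms which vanish
on $E^+$. Therefore
\begin{equation}\label{cut}
u\in U^+\ \text{and}\ uv\in E^+\quad\Longrightarrow\quad u\in P^+ .
\end{equation}
Expanding $gv$ in eigenvectors of $a$, we also get
\begin{equation}\label{line}
a^nga^{-n}\in B_{R_0}\quad\Longrightarrow\quad
\dist(gv,\R v)\le Ce^{-\lambda n}.
\end{equation}
Define $E^-\subset W^-$ in the same way, and put $E_x^\pm=g_x^{-1}E^\pm$ for
$x\in X_0$. If $x,y\in K_1$ lie in one atom of $\xi$, then $E_x^+=E_y^+$. The
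distance between two subspaces is the norm of the difference of the
orthogonal projections onto them.

\begin{proposition}\label{zero}
The sets $\{E_x^+:x\in K\}$ and $\{E_x^-:x\in K\}$ have upper box dimension
zero.
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$, and let $n$ be large. Let $Q_1,\dots,Q_I$ be the
nonempty intersections of $K_1$ with atoms of $\mathcal P_n$. By \eqref{smb},
$I\le e^{(h+\epsilon)n}$.

Suppose that $x_1,\dots,x_J\in K$ and that the spaces $E_{x_j}^+$ are
$e^{-\lambda n/2}$-separated. Put $p_j(i)=\mu_{x_j}^{(0)}(Q_i)$. Then
$c_0\le\sum_ip_j(i)\le1$. If $y\in Q_i\cap\xi(x_j)$, then by \eqref{bowen}
every point of this intersection has the form $uy$ with
$u\in V_y\cap a^{-n}B_{R_0}a^n$. So \eqref{decay} gives
$$p_j(i)\le e^{-(h-\epsilon)n}.$$

Now let $j\ne j'$. There is a linear form $\ell$ of norm one which vanishes
on $E_{x_{j'}}^+$ and has norm at least $e^{-\lambda n/2}$ on $E_{x_j}^+$.
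The vectors $u^{-1}v$ with $u\in B_1\cap P^+$ span $E^+$. Hence the
polynomial
$$f(u)=\ell(g_{x_j}^{-1}u^{-1}v),$$
whose degree is bounded, satisfies $\|f\|\ge ce^{-\lambda n/2}$.

Suppose that $p_{j'}(i)>0$, and choose $y'\in Q_i\cap\xi(x_{j'})$. Let
$y=ux_j\in Q_i$ with $u\in V_{x_j}$. By \eqref{bowen} and \eqref{line}, the
vector
$$g_{x_j}^{-1}u^{-1}v=g_y^{-1}v=g_{y'}^{-1}(g_{y'}g_y^{-1})v$$
is within $Ce^{-\lambda n}$ of the line $\R g_{y'}^{-1}v$. This line lies in
$E_{y'}^+=E_{x_{j'}}^+$. Thus $|f(u)|\le Ce^{-\lambda n}$, and Lemma
\ref{noncon} yields
$$\sum_{i:\ p_{j'}(i)>0}p_j(i)\le e^{-\delta\lambda n/3}.$$
Here $\delta$ does not depend on $\epsilon$. By the Cauchy--Schwarz
inequality,
$$(c_0J)^2\le I\sum_i\Big(\sum_jp_j(i)\Big)^2
\le e^{2\epsilon n}\big(J+J^2e^{-\delta\lambda n/3}\big).$$
If $6\epsilon<\delta\lambda$, it follows that $J\le2c_0^{-2}e^{2\epsilon n}$
for all large $n$. Since $\epsilon$ is arbitrary, the first set has upper box
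dimension zero. The second is treated in the same way.
\end{proof}

Let $\bM$ be the identity component of the algebraic subgroup of $\bG$ which
preserves both $E^+$ and $E^-$. It is defined over $\R$ and contains $A$.

\begin{proposition}\label{joint}
The Lie algebra of $\bM$ is $\m=\p^-\oplus\m^0\oplus\p^+$. In particular,
$\p$ is an ideal of $\m$.
\end{proposition}

\begin{proof}
By \eqref{cut}, $\m\cap\fu^\pm\subset\p^\pm$. By symmetry it remains to show
that $P^+$ preserves $E^-$. Suppose that it does not. Then there are
$w\in E^-$ and a linear form $\ell$ vanishing on $E^-$ such that
$f(u)=\ell(uw)$ is not identically zero on $P^+$.

Choose $x\in K$ with $\mu_x^{(0)}(K)>0$. By Proposition \ref{zero}, as
$t\to0$ we can divide $K$ into $t^{-o(1)}$ pieces on each of which $E_y^-$
varies by at most $t$. Let $ux$ and $u_0x$ lie in one piece, with
$u,u_0\in V_x$. Then $u_0u^{-1}E^-$ is within $Ct$ of $E^-$, so
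$|f(u_0u^{-1})|\le Ct$. The polynomials $u\mapsto f(u_0u^{-1})$ have bounded
degree, and their norms are bounded away from zero. By Lemma \ref{noncon},
each piece has $\mu_x^{(0)}$-measure $O(t^\delta)$. Letting $t\to0$ gives
$\mu_x^{(0)}(K)=0$, a contradiction.

Finally, $\m^0$ normalizes $\p^\pm=\m\cap\fu^\pm$, and these generate $\p$.
\end{proof}

\subsection{\it Step 4: Returns close to $\bM$}

\begin{proposition}\label{returns}
For a.e.\ $x\in K$ and all large $n$ there are nonempty sets
$\Sigma_n^\pm\subset P^\pm$, and elements $\sigma_u\in G$ for
$u\in\Sigma_n^+\cup\Sigma_n^-$, with the following properties.
\begin{enumerate}
\item[(a)] $\sigma_uu\in g_x\Gamma g_x^{-1}$, and $\|u\|\le e^{C_0n}$ for a
constant $C_0$.
\item[(b)] As $n\to\infty$, uniformly in $u$, we have $\sigma_u\to e$, and
both $\dist(\sigma_uE^+,E^+)$ and $\dist(\sigma_uE^-,E^-)$ decay faster than
any exponential.
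\item[(c)] For every $d$, uniformly over polynomials $f$ of degree at most
$d$ on $P^\pm$, the differential at the identity satisfies
$\|d_ef\|\le e^{-\lambda n+o(n)}\sup_{\Sigma_n^\pm}|f|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{zero}, there are $\beta_n\to\infty$ and finite partitions
$\mathcal C_n$ of $K$ with $\log|\mathcal C_n|=o(n)$, such that on each piece
$g_y$ varies by at most $1/n$, and $E_y^+$ and $E_y^-$ vary by at most
$e^{-\beta_nn}$.

For any measurable set $Q$ and any $t>0$ we have
$\mu\{x\in Q:\mu_x^{(-n)}(Q)<t\}\le t$. Apply this to the intersections of
the pieces with $a^nK$, taking $t=n^{-2}|\mathcal C_n|^{-1}$. By the
Borel--Cantelli lemma, the following holds for a.e.\ $x\in K$ and all large
$n$ such that $z=a^{-n}x\in K$. The set
$$\Theta_n=\{u\in V_z\cap P^+:\ uz\in K,\ a^nuz\in\mathcal C_n(x)\}$$
satisfies $\nu_z(\Theta_n)\ge n^{-2}|\mathcal C_n|^{-1}=e^{-o(n)}$. Lemma
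\ref{noncon} then gives $\sup_{\Theta_n}|f|\ge e^{-o(n)}\|f\|$ for all
$f\in\Pol_d$.

Put $\Sigma_n^+=a^n\Theta_na^{-n}$. Applying the last inequality to
$u\mapsto f(a^nua^{-n})$ proves (c). For $u\in\Sigma_n^+$ the point $y=ux$
lies in $\mathcal C_n(x)$. Put $\sigma_u=g_xg_y^{-1}$. Then
$\sigma_uug_x\in g_x\Gamma$ and $\sigma_uE^\pm=g_xE_y^\pm$, which gives (a)
and (b).

For an arbitrary large $n$, the ergodic theorem provides $n'\in[n,2n]$ with
$a^{-n'}x\in K$, and we use the set constructed for $n'$. The sets
$\Sigma_n^-$ are obtained in the same way.
\end{proof}

\section{Proof of Theorem \ref{rational}}

Fix a point $x$ as in Proposition \ref{returns} at which $\s$ is the smallest
rational subspace containing $\p$. Conjugating all our objects by $g_x^{-1}$,
we may assume that $g_x=e$. This does not affect (Z), since $\g_u$ is an
ideal. Let $\bP^\pm$ be the Zariski closures of $P^\pm$, and let $\bP$ be the
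group they generate. It is a connected normal subgroup of $\bM$ with Lie
algebra $\p$. The algebra $\p$ is spanned by nilpotent matrices, namely by
the conjugates of $\p^\pm$.

\subsection{An asymptotic field}
To make the approximate relations exact we use Robinson's field of asymptotic
numbers \cite{LR}. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. By
``most $n$'' we mean a set of $n$ belonging to $\omega$. A real sequence
$(t_n)$ is \emph{moderate} if, for some $C$, we have $|t_n|\le e^{Cn}$ for
most $n$. It is \emph{negligible} if, for every $C$, we have
$|t_n|\le e^{-Cn}$ for most $n$. Moderate sequences modulo negligible ones
form a real closed field $\F\supset\R$. An element of $\F$ which is bounded
by a real number is infinitesimally close to a unique real number, its
\emph{standard part}.

Let $\K\subset\F$ be the subfield represented by rational sequences with
moderate numerators and denominators. Such a sequence is negligible only if
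it vanishes for most $n$. So a polynomial identity between elements of $\K$
holds if and only if it holds for most terms of these sequences. More
generally, let $\theta_1,\dots,\theta_j$ be real algebraic numbers which are
linearly independent over $\Q$. By Liouville's inequality, a nontrivial
integer combination of them is bounded below by a negative power of the size
of its coefficients. Therefore
\begin{equation}\label{disjoint}
\theta_1,\dots,\theta_j\ \text{ are linearly independent over }\K .
\end{equation}

We extend real vector spaces and algebraic groups to $\F$ without changing
notation. A nilpotent element of $\g(\K)$ is represented by rational
nilpotent matrices, so it lies in $\g_u$. Condition (Z) remains true over
$\F$, as one sees by normalizing a nilpotent matrix and taking its standard
part. The algebra $\g_u$ is spanned by nilpotent matrices, so it is algebraic
and closed under Jordan decomposition. The same is then true of $\g_u^0$.
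Hence
\begin{equation}\label{ss}
\text{every element of }\g_u^0(\F)\text{ is semisimple.}
\end{equation}

\begin{lemma}\label{radical}
Let $\bL$ be a $\K$-subgroup of $\bG$ whose Lie algebra satisfies
$\p\subset\fl\subset\m$. Then the Lie algebra of the unipotent radical of
$\bL$ is $\Ad(a)$-invariant and lies in $\p^-\oplus\p^+$.
\end{lemma}

\begin{proof}
By Proposition \ref{joint}, every subspace between $\p$ and $\m$ is
$\Ad(a)$-invariant. So $a$ normalizes the identity component of $\bL$ and its
unipotent radical. The Lie algebra of the latter consists of nilpotent
matrices and is defined over $\K$, so it lies in $\g_u$. By \eqref{ss} it
meets $\g^0$ trivially.
\end{proof}

\subsection{\it Step 1: The returns generate a group containing $\bP$}
Let $j\ge1$. Choose a sign and a sequence $u_n\in\Sigma_{jn}^\pm$. Let $u$
and $\sigma$ be the classes of $(u_n)$ and $(\sigma_{u_n})$. We call
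$\gamma=\sigma u$ a \emph{return of order} $j$. By Proposition \ref{returns},
$u\in\bP^\pm(\F)$, and $\gamma$ is represented by elements of $\Gamma$. The
element $\sigma$ preserves $E^+$ and $E^-$ exactly. It is infinitesimally
close to $e$, so it lies in the identity component $\bM$. Thus
$\gamma\in\bG(\K)\cap\bM(\F)$.

Let $\bL$ be the Zariski closure of the group generated by all returns. Let
$\bL_1$ be the Zariski closure of the group generated by the returns of order
one. Both are defined over $\K$ and contained in $\bM$.

Each of them is the stabilizer of a vector $w\in W(\K)$, where $W$ is a
representation of $\SL_m$ defined over $\Q$. Indeed, by Chevalley's theorem
it is the stabilizer of a $\K$-line in such a representation. A return acts
on this line by $\pm1$, because an invertible integer matrix has no other
rational eigenvalues. We take for $w$ the tensor square of a generator of the
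line.

\begin{lemma}\label{fixed}
Let $W$ be a representation of $\bM$ defined over $\R$, and let $w\in W(\F)$
be fixed by all returns of order $j$. Let $\varepsilon\in\F$ be the class of
$(e^{-\lambda n/2})$. Then $\|Yw\|\le\varepsilon^j\|w\|$ for every real $Y$
in $\p^+$ or $\p^-$.
\end{lemma}

\begin{proof}
We may assume that $w\ne0$. Represent it by a sequence $(w_n)$. Choose
$u_n\in\Sigma_{jn}^\pm$ so that $\|u_nw_n\|$ is at least half of the supremum
over this set. The resulting return $\sigma u$ fixes $w$, so
$\|uw\|=\|\sigma^{-1}w\|<2\|w\|$. Hence the supremum is at most $4\|w_n\|$
for most $n$. Now apply Proposition \ref{returns}(c) to the coordinates of
the polynomial map $u\mapsto uw_n$.
\end{proof}

Only the zero element of $\F$ is bounded by all powers of $\varepsilon$. So a
vector whose stabilizer is $\bL$ is annihilated by $\p^\pm$, and we obtain
$\bP\subset\bL$.

Let $\bR$ be the unipotent radical of $\bL$, with Lie algebra $\fr'$. By
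Lemma \ref{radical}, $\fr'\subset\p^-\oplus\p^+$. Let $\s'$ be the smallest
subspace which is defined over $\K$ and contains $\p$. The returns are
$\K$-points which normalize $\p$, so $\bL$ normalizes $\s'$. Moreover
$\fr'\subset\s'\subset[\fl,\fl]+\fr'$, because the last space contains every
nilpotent matrix of $\fl$. Thus $\s'/\fr'$ is a semisimple ideal of
$\fl/\fr'$. Consequently $\s'$ is the Lie algebra of a connected normal
$\K$-subgroup $\bS$ of $\bL$ with radical $\bR$. The group $\bP/\bR$ is
normal in $\bS/\bR$, so it is semisimple.

\subsection{\it Step 2: Returns of order one suffice}
We need a bound on the size of generators which does not depend on $\omega$.

\begin{lemma}\label{LS}
$\bL=\bS$.
\end{lemma}

\begin{proof}
Since $\bS$ has no nontrivial characters, it is the stabilizer of a vector in
a representation $W$ of $\SL_m$ defined over $\Q$. The space $W'$ of
$\bS$-fixed vectors is defined over $\K$, and $\bL$ acts on it with kernel
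$\bS$.

Let $\gamma=\sigma u$ be a return. As $u\in\bS$, the elements $\gamma$ and
$\sigma$ agree on $W'$. So the characteristic polynomial of $\gamma$ on $W'$
is infinitesimally close to $(t-1)^{\dim W'}$. It is also a monic divisor,
over $\K$, of the characteristic polynomial of $\gamma$ on $W$. By Gauss'
lemma it is represented by integer polynomials. Hence it equals
$(t-1)^{\dim W'}$.

Thus $\gamma$ acts on $W'$ as $\exp Y$, where $Y\in\fl(\K)$ is the logarithm
of the unipotent part of $\gamma$. We have $Y\in\g_u\cap\m$. Write
$Y=Y^0+Y'$ with $Y^0\in\g_u^0$ and $Y'\in\p^-\oplus\p^+$. Then $Y'$
annihilates $W'$, and $Y^0$ is semisimple by \eqref{ss}. So the action of $Y$
on $W'$ is both nilpotent and semisimple, and hence zero. It follows that
$\gamma\in\bS$.
\end{proof}

\begin{lemma}\label{L1}
$\bL_1=\bS$. In particular, $\bP\subset\bL_1$.
\end{lemma}

\begin{proof}
Let $\bD$ be the last term of the derived series of $\bP$. It is perfect,
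defined over $\R$ and normal in $\bM$, and $\bD\bR=\bP$.

We first show that $\bD\subset\bL_1$. Let $w\in W(\K)$ have stabilizer
$\bL_1$, and let $W^{\bD}$ be the space of $\bD$-fixed vectors. The quotient
$W/W^{\bD}$ is a real representation of $\bM$. It has no nonzero $\bD$-fixed
vector, since such a vector would give a nontrivial homomorphism from $\bD$
to the vector group $W^{\bD}$. Suppose that the image of $w$ in the quotient
is nonzero, and scale it to have norm one. By Lemma \ref{fixed}, its standard
part is annihilated by $\p^\pm$, and so is fixed by $\bD$. This contradiction
shows that $\bD$ fixes $w$.

Let $\bD'\subset\bL_1$ be the smallest $\K$-subgroup containing $\bD$. It is
normalized by all returns, so it is normal in $\bL=\bS$. The $\K$-group
$\bD'\bR$ contains $\bP$, so it equals $\bS$. Hence $\bS/\bD'$ is unipotent.
If $\bL_1\ne\bS$, there is therefore a nontrivial homomorphism $\phi$ from
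$\bS$ to the additive group, defined over $\K$, which vanishes on $\bL_1$.

We have $\s'=[\s',\s']+\fr'$. Both summands are $\Ad(a)$-invariant, and
$\fr'\cap\g^0=0$. So $d\phi$ vanishes on $\s'\cap\g^0$, and $\phi$ vanishes
on the centralizer of $a$ in $\bS$. Multiplying $\phi$ by an element of $\F$,
we may assume that $d\phi$ has norm at most one on $\p^+$ and on $\p^-$, with
equality on one of them, say $\p^+$. On $\bP^\pm$ we have
$\phi=d\phi\circ\log$. Apply Proposition \ref{returns}(c) to a sequence of
real polynomials representing $\phi|_{\bP^+}$. This gives a return
$\gamma=\sigma u$ of order one for which $\phi(u)$ is infinitely large.

Let $\bM^0$ be the centralizer of $a$ in $\bM$. By Proposition \ref{joint},
the product map $\bP^-\times\bM^0\times\bP^+\to\bM$ is an open immersion
defined over $\R$. So $\sigma=\sigma^-\sigma^0\sigma^+$, with all three
factors infinitesimally close to $e$. Since $\sigma=\gamma u^{-1}$ lies in
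$\bS$, so does $\sigma^0$, and $\phi(\sigma^0)=0$. Thus $\phi(\sigma)$ is
infinitesimal. This contradicts $0=\phi(\gamma)=\phi(\sigma)+\phi(u)$.
\end{proof}

\subsection{\it Step 3: The algebra $\p$ is defined over a number field}
We use Gelfond's criterion in the following form, which is a consequence of
\cite[Theorem 2b]{DS}.
\begin{quote}
Let $\theta\in\R$, and fix $d$ and $C_1$. Suppose that for every $C$ and all
large $n$ there is a nonzero $f\in\Z[t]$, of degree at most $d$ and height at
most $e^{C_1n}$, with $|f(\theta)|\le e^{-Cn}$. Then $\theta$ is algebraic.
\end{quote}

Let $\pi$ be the representation of $\bG$ on $W=W^+\oplus W^-$, and put
$I=(\dim W)^2$. Let $\mathcal A$ be the unital algebra generated by the
images under $\pi$ of the returns of order one. The span of the products of
length at most $j$ grows strictly with $j$ until it stabilizes. So
$\mathcal A$ is spanned by $\pi(\gamma_1),\dots,\pi(\gamma_I)$, where each
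$\gamma_i$ is a product of at most $I$ such returns. In particular,
$\gamma_i$ is represented by integer matrices of norm at most
$(2e^{C_0n})^I$.

The set $\bL'=\{g\in\bG:\pi(g)\in\mathcal A\}$ is a $\K$-group which contains
$\bL_1$ and preserves $E^+$ and $E^-$. Its Lie algebra is
\begin{equation}\label{lprime}
\fl'=\big\{Y\in\g:\ d\pi(Y)\in
\operatorname{span}(\pi(\gamma_1),\dots,\pi(\gamma_I))\big\}.
\end{equation}
By Lemma \ref{L1}, $\p\subset\fl'\subset\m$.

We now work over the algebraic closure of $\F$. Call an ideal of $\fl'$
\emph{distinguished} if it is spanned by nilpotent matrices and contains
every ideal of $\fl'$ which consists of nilpotent matrices. By Proposition
\ref{joint} and Lemma \ref{radical}, $\p$ is distinguished. There are only
finitely many distinguished ideals, since modulo the unipotent radical each
is a sum of simple ideals.

Fix a rational basis of $\g$, and consider the following statement about
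$(\gamma_1,\dots,\gamma_I,t)$: the number $t$ is a ratio of two Pl\"ucker
coordinates of a distinguished ideal of the space \eqref{lprime}. This is a
first order statement in the language of fields. By elimination of
quantifiers for algebraically closed fields of characteristic zero, it is
equivalent to a Boolean combination of finitely many equations
$\Phi_j(\gamma_1,\dots,\gamma_I,t)=0$. The $\Phi_j$ are integer polynomials
which do not depend on $\omega$.

Let $\theta\in\R$ be a ratio of two Pl\"ucker coordinates of $\p$. For our
$\gamma_i$ the statement holds for $t=\theta$, and it holds for only finitely
many $t$. So some $\Phi_j(\gamma_1,\dots,\gamma_I,\cdot)$ vanishes at
$\theta$ without being identically zero. Otherwise all but finitely many $t$
would satisfy exactly the same equations as $\theta$.

Substitute the integer matrices which represent the $\gamma_i$. For every $C$
and most $n$ we obtain a nonzero $f\in\Z[t]$, of degree at most $d$ and
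height at most $e^{C_1n}$, with $|f(\theta)|\le e^{-Cn}$. Here $d$ and $C_1$
depend on neither $\omega$ nor $C$. For a given $C$, the set of $n$ for which
such an $f$ exists thus belongs to every nonprincipal ultrafilter, so it is
cofinite. By Gelfond's criterion, $\theta$ is algebraic. Hence $\p$ is
defined over a real number field.

\subsection{\it Step 4: Conclusion}
Let $\theta_1,\dots,\theta_j$ be a basis of this number field over $\Q$. Then
$\p$ is spanned by vectors $\sum_i\theta_iY_i$ with $Y_i\in\g(\Q)$. By
\eqref{disjoint}, a $\K$-linear form which vanishes on $\p$ vanishes on all
the $Y_i$. So $\s'$ contains their span, and therefore contains $\s$. The
reverse inclusion holds by the definition of $\s'$. Thus $\s'$ is the
extension of $\s$ to $\F$.

It follows that $\s$ is a subalgebra between $\p$ and $\m$. By Proposition
\ref{joint}, $\s\cap\fu^\pm=\p^\pm$, that is, $\s^\chi=\p_\chi$ for all
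$\chi$. The radical of $\s$ extends to $\fr'$, which consists of nilpotent
matrices and lies in $\p^-\oplus\p^+$. This proves Theorem \ref{rational},
and with it Theorem \ref{main}. \qed

\section{Proof of Corollaries \ref{semisimple}, \ref{irreducible} and
\ref{division}.}

\subsection{Proof of Corollary \ref{semisimple}.}
Here $\g(\Q)$ has no nonzero nilpotent elements. So the $\mu$-rational ideal
$\fr$ is zero, and $\s$ is semisimple. If $r=0$, then $S=H$. Otherwise let
$\pi$ be the representation of $N$ on $\s_1/\h$. To $x\in Nx_0$ assign the
image of $\Lambda_x\cap\s_1$ in $\s_1/\h$. This is an $N$-equivariant map
onto a $\pi(N)$-orbit in the space of lattices of a fixed covolume in
$\s_1/\h$. The group $A$ acts there through $A/\exp\w_1\cong\R$.

Choose $\chi$ with $\s_1^\chi\not\subset\h$, and choose $b\in A$ which
expands $U_\chi$. Since $\s_1/\h$ has trivial center, $\pi$ is nontrivial on
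$P_\chi$. Suppose that $b$ has zero entropy for the image of $\mu$. By (L4)
and (L5), the support group of this image along the unstable group of
$\pi(b)$ is trivial. By Lemma \ref{support} and (L1), we then have $\pi(u)=e$
for $\mu_x^\chi$-a.e.\ $u$. This contradicts the Zariski density of
$\supp\mu_x^\chi$ in $P_\chi$. \qed

\subsection{Proof of Corollary \ref{irreducible}.}
By conclusion (5) of Theorem \ref{main}, positive entropy implies $\s\ne0$.
If $\s\ne\g$, then $\s$ is not an ideal, because $\g$ has no proper nonzero
rational ideals. So $\dim N<\dim G$.

If $\s=\g$, then $\h$ is either $0$ or $\g$. In the first case $r=1$ and
$\s_1=\g$, so $\w_1$ is central in $\g$. This is impossible, as
$\dim\w_1\ge1$. Hence $H=G$, and $\mu$ is the Haar measure. \qed

\subsection{Proof of Corollary \ref{division}.}
The lattice $\Gamma$ is uniform, so $\s$ is semisimple and nonzero, as above.
By the preceding proof it suffices to show that $\s=\g$. After a conjugation
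we may assume that $\s$ is defined over $\Q$. The associative algebra
generated by $\s(\Q)$ is a noncommutative division subalgebra of $D$. Since
$p$ is prime, it is all of $D$. So $\s$ acts irreducibly on $\C^p$.

By a theorem of Gabber \cite[Theorem 1.6]{Kz}, a proper irreducible
semisimple subalgebra of $\mathfrak{sl}(p,\C)$ is $\mathfrak{sl}_2$,
$\mathfrak{so}_p$ or, for $p=7$, of type $G_2$. Each of these preserves a
nondegenerate bilinear form. The adjoint with respect to this form is an
antiautomorphism of the matrix algebra which acts as $-1$ on $\s(\Q)$, and so
preserves $D$. Then $D$ is isomorphic to its opposite algebra. This is
impossible, because its class in the Brauer group has odd order $p$. \qed

\end{document}
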